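\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\KK}{\mathcal K}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\wk}{\mathrm{wk}}
\newcommand{\fin}{\mathrm{fin}}
\DeclareMathOperator{\den}{den}

\title{S\'ark\"ozy's Theorem for Intersective Polynomial Maps in Every Characteristic}
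\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove S\'ark\"ozy's theorem with a power saving for every polynomial map for which it holds qualitatively, over both $\F_q[t]$ and $\Z$. Green, and Li and Sauermann, obtained a power saving in $\F_q[t]$ for polynomials with constant term zero. We replace this hypothesis by the necessary condition that the image meets every subgroup of finite index, and we allow any degree, any number of variables and any number of components. Over the integers, power savings were recently obtained for a single polynomial, and our theorem gives them for vectors of polynomials. For example, a subset of $\{1,\dots,N\}\times\{1,\dots,N^2\}$ with no nonzero difference $(b,b^2)$ has size $O(N^{3-c})$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about power-saving forms of the following theorem of Furstenberg \cite{Fu} and S\'ark\"ozy \cite{Sa}.

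\begin{theorem}[S\'ark\"ozy's Theorem]
A subset of $\{1,\dots,N\}$ in which no two distinct elements differ by a square has size $o(N)$.
\end{theorem}

The question makes sense for any polynomial map. Let $\OO$ be $\Z$ or $\F_q[t]$. In the second case, write $p$ for the characteristic and $|x|=q^{\deg x}$. For a nonconstant polynomial map $F\colon\OO^r\to\OO^s$ with coefficients in $\OO$, let $\alpha_F(N)$ be the largest size of a set $A\subset\{x\in\OO^s:|x_1|,\dots,|x_s|<N\}$ in which no two distinct elements differ by a value of $F$. The trivial bound is $\alpha_F(N)=O(N^s)$.

The first power saving for squares was found in $\F_q[t]$ by Green \cite{Gr}, using the polynomial method of Croot, Lev and Pach \cite{CLP}. For general polynomials he needed a condition on the number of roots, which Li and Sauermann \cite{LS} removed.

\begin{theorem}[\cite{Gr,LS}]\label{thm:LS}
If $F\in\F_q[x]$ has degree $k$ and $F(0)=0$, then $\alpha_F(N)=O(N^{1-c})$ for some $c=c(q,k)>0$.
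\end{theorem}

Bienvenu, L\^e and Wathodkar \cite{BLW} noted that the coefficients may lie in $\F_q[t]$. In all these arguments it is essential that $F$ has a root.

A root is more than the problem requires. Call $F$ \emph{intersective} if $F(\OO^r)$ meets every additive subgroup of finite index in $\OO^s$. If $F$ is not intersective, then a subgroup shows that $\alpha_F(N)\gg N^s$. Over $\Z$, and over $\F_q[t]$ when $\deg F<p$, the condition says that $F$ has a zero modulo every nonzero element of $\OO$. For the qualitative theory in characteristic $p$ we refer to Bergelson and Leibman \cite{BL}, L\^e, Liu and Wooley \cite{LLW}, and Ackelsberg and Bergelson \cite{AB}.

Over the integers, Green and Sawhney \cite{GS} proved the bound $O(N\exp(-c\sqrt{\log N}))$ for squares. Two recent preprints of OpenAI give a power saving.

\begin{theorem}[\cite{OA1,OA2}]\label{thm:OA}
If $F\in\Z[x]$ is intersective and has degree $k$, then $\alpha_F(N)=O_F(N^{1-c})$ for some $c=c(k)>0$.
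\end{theorem}

For maps with several components the known bounds are much weaker. For the moment curve $(b,b^2,\dots,b^k)$, Lyall and Magyar \cite{LM} saved a power of $\log N$. We show that a power saving holds in all of these problems.

\begin{theorem}\label{thm:main}
Let $\OO$ be $\Z$ or $\F_q[t]$, and let $k,r\ge1$. There is a constant $c=c(\OO,k,r)>0$ such that every nonconstant intersective polynomial map $F\colon\OO^r\to\OO^s$ of degree at most $k$ satisfies
\[\alpha_F(N)=O_F(N^{s-c}).\]
\end{theorem}

So for every polynomial map, either a subgroup of finite index avoids all its values, or there is a power saving. Our value of $c$ is extremely small, and Theorem~\ref{thm:LS} gives a much better exponent when it applies. We record two special cases. The first removes the remaining hypothesis of Theorem~\ref{thm:LS} as far as is possible.

\begin{corollary}\label{cor:ff}
If $F\in\F_q[t][x]$ is intersective and has degree $k\geq 1$, then $\alpha_F(N)=O_F(N^{1-c})$ for some $c=c(q,k)>0$.
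\end{corollary}

\begin{corollary}\label{cor:curve}
For each $k$ there is $c>0$ such that every subset of $\prod_{j=1}^k\{1,\dots,N^j\}$ with no nonzero difference $(b,b^2,\dots,b^k)$ has density $O(N^{-c})$.
\end{corollary}

Corollary~\ref{cor:curve} follows by cutting the box into cubes. By choosing an integral basis, Theorem~\ref{thm:main} also extends to the ring of integers of any number field, and to any ring that is a finite free $\F_q[t]$-algebra.

The two corollaries are closely related. Let $p>7$, let $a,b\in\F_q[t]$ be distinct monic irreducibles, each a square modulo the other, and put $f=(x^2-a)(x^2-b)(x^2-ab)$. The map $(f,xf)$ is intersective. Hence so is the single polynomial $f^p+t(xf)^p$, which has no root in $\F_q[t]$. Avoiding its values is the same as avoiding the plane curve $(f,xf)$ in disguise.

We take our overall plan from \cite{OA1,OA2}. One lifts the set to a product over primes, and evaluates there a multilinear form that is \emph{reflection positive}. Such a form satisfies H\"older's inequality (compare Hatami \cite{Ha} and Conlon and Lee \cite{CL}), so it is bounded below by a power of the density. In \cite{OA1,OA2} the factor at a prime is a probability measure on tuples in which many prescribed pairs differ by values of $F$. This suits a single polynomial, whose values have positive density modulo a prime. A curve has too few such tuples. For example, no two points have two common out-neighbours along the parabola.

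Our new ingredient is a \emph{signed} reflection positive form which, in a weak norm, is close to a form supported on the curve. At a prime $P$, Weil's bound supplies a small parameter $\rho\asymp|P|^{-1/2}$. An error of $\rho^2$ would just fail to be summable over $P$, and our construction achieves $\rho^{2+c}$. It uses nothing about the curve except Weil's bound.

\medskip
\textit{Organization}. Section 2 contains tools on reflection positivity and exponential sums. The form at a single prime is built in Section 3. In Section 4 we combine all primes, and in Section 5 we deduce Theorem~\ref{thm:main}. Implied constants may depend on $\OO,k,r$, and any dependence on $F$ is indicated.

\section{Preliminary tools}

\subsection{Reflection positivity}
Fix $n=512$ and $w=500$, and put $I=(\Z/2n\Z)^w$ and $d=|I|$. We call the elements of $I$ \emph{slots}. For a direction $\ell\in\{1,\dots,w\}$ and $c\in\Z/2n\Z$, the \emph{reflection between $c-1$ and $c$} is the map $\sigma$ that replaces $i_\ell$ by $2c-1-i_\ell$. It exchanges its two \emph{sides}, $I_+=\{i:i_\ell\in\{c,\dots,c+n-1\}\}$ and $I_-=I\setminus I_+$. It \emph{cuts} a set of slots if the set meets both sides. The reflections generate a group $G$ that acts simply transitively on $I$.

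A \emph{labelling} is any function $\varphi$ on $I$. Its \emph{folds} $\varphi^\pm$ are the $\sigma$-invariant labellings that agree with $\varphi$ on $I_\pm$.

\begin{lemma}\label{lem:pot}
There is a bounded $G$-invariant function $\pi\ge1$ on labellings such that $\pi(\varphi^+)+\pi(\varphi^-)\ge2\pi(\varphi)+1$ whenever $\varphi\circ\sigma\ne\varphi$.
\end{lemma}

\begin{proof}
Put $\chi_0(0)=2n$ and $\chi_0(a)=\frac1{1+a}+\frac1{1+2n-a}$ for $0<a<2n$, and let $\chi(i,i')=\prod_\ell\chi_0(i_\ell-i'_\ell)$. The matrix $(\chi(i,\sigma i'))_{i,i'\in I_+}$ is a tensor product. One factor is $(\frac1{a+b}+\frac1{2n+2-a-b})_{1\le a,b\le n}$, a sum of two positive definite Cauchy matrices, and the others are diagonally dominant. So the matrix is positive definite.

Let $\pi(\varphi)=C\sum_{\varphi(i)=\varphi(i')}\chi(i,i')$. Then $\pi(\varphi^+)+\pi(\varphi^-)-2\pi(\varphi)$ is $2C$ times the sum, over all labels $\lambda$, of this quadratic form at $1_{\varphi=\lambda}-1_{\varphi\circ\sigma=\lambda}$. Take $C$ large.
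\end{proof}

Let $U$ be a finite-dimensional real vector space. A \emph{cluster} with \emph{support} $S\subset I$ is a multilinear form in vectors $(f_i)_{i\in S}$ of $U$. Formal sums of clusters form a commutative algebra, in which clusters with overlapping supports have product zero. An element is \emph{$\sigma$-positive} if it is a sum of products $AA^\sigma$, where each $A$ is a sum of clusters supported in $I_+$. A form $\Lambda$ with support $I$ is \emph{reflection positive} if it is $\sigma$-positive for every $\sigma$. Tensor products of such forms are again reflection positive.

\begin{lemma}\label{lem:holder}
Let $\Lambda$ be reflection positive and put $\|f\|=\Lambda(f,\dots,f)^{1/d}$. Then $|\Lambda((f_i)_{i\in I})|\le\prod_i\|f_i\|$. In particular $\|\cdot\|$ is a seminorm.
\end{lemma}

\begin{proof}
Suppose that $\|f_i\|\le1$ for all $i$. Among the maps $\varphi\colon I\to I$ that maximize $|\Lambda((f_{\varphi(i)}))|$, take one with $\pi(\varphi)$ largest. By Cauchy--Schwarz, both folds of $\varphi$ in any reflection are also maximizers. By Lemma~\ref{lem:pot}, $\varphi$ is invariant under all reflections and hence constant. So the maximum is at most $1$. The general case follows by scaling.
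\end{proof}

The next lemma is the standard source of reflection positivity in statistical mechanics \cite{FILS}. Fix a linear functional $E$ on $U$. For a sum $C$ of clusters with nonempty supports, $\exp(C)$ is the sum of all products of clusters of $C$ with disjoint supports. We regard it as a form with support $I$ by applying $E$ at the unused slots.

\begin{lemma}\label{lem:exp}
Suppose that $C$ is $G$-invariant and that, for every $\sigma$, the sum of the clusters of $C$ cut by $\sigma$ is $\sigma$-positive. Then $\exp(C)$ is reflection positive.
\end{lemma}

\begin{proof}
Write $C=A+A^\sigma+C'$, with $A$ supported in $I_+$ and $C'$ being $\sigma$-positive. Then $\exp(C)=e^A(e^A)^\sigma\sum_m(C')^m/m!$, and products of $\sigma$-positive elements are $\sigma$-positive.
\end{proof}

Now let $U=\R^V$ for a finite set $V$, and let $E$ be the average. A cluster $T$ with support $S$ has coefficients $T(x)=T((1_{x_i})_{i\in S})$ for $x\in V^S$. Its \emph{mass} is $\sum_xT(x)$, and we put $\|T\|_1=\sum_x|T(x)|$. Its \emph{weak norm} is
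\[\|T\|_\wk=\sup\Big|\sum_{x\in V^S}T(x)\,\Lambda\big((F_i(x_i))_{i\in S},(F_i)_{i\notin S}\big)\Big|.\]
The supremum is over all reflection positive forms $\Lambda$, on any space, and all vectors $F_i(x)$ and $F_i$ of seminorm at most $1$. In our application, $\Lambda$ will be the contribution of the other primes.

By Lemma~\ref{lem:holder} we have $\|T\|_\wk\le\|T\|_1$. Fixing the variables of $T'$ gives $\|TT'\|_\wk\le\|T\|_\wk\|T'\|_1$, and the same holds for $T\otimes T'$ on $V\times V'$. We call this \emph{conditioning on} $T'$.

Kernels on finite sets act by $Bf(x)=\E_yB(x,y)f(y)$, and $\|B\|$ is the norm on $L^2$. Suppose that $T=\E_{x,y}A_xB(x,y)A'_y$, with $A_x$ supported in $I_+$ and $A'_y$ in $I_-$. Define the folds $T^+=\E_xA_xA_x^\sigma$ and $T^-=\E_yA'_y(A'_y)^\sigma$. The singular value decomposition of $B$ and Cauchy--Schwarz give
\begin{gather}
\|T\|_\wk\le\|B\|\,\|T^+\|_\wk^{1/2}\,\|T^-\|_\wk^{1/2},\label{eq:CS}\\
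T+T^\sigma+\|B\|(\theta T^++\theta^{-1}T^-)\ \text{ is $\sigma$-positive for every $\theta>0$.}\label{eq:dom}
\end{gather}
The identity operator is allowed as $B$.

A \emph{chain} in direction $\ell$ is a cluster of the form
\[\E_{x_1,\dots,x_m}\prod_{a=1}^{m-1}B_a(x_a,x_{a+1})\prod_{a=1}^m\prod_{i\in S_a}f_i(\xi_i(x_a)).\]
Here each $x_a$ ranges over a finite set, the $\xi_i$ are maps to $V$, and the $\ell$th coordinates of $S_1,\dots,S_m$ lie in successive disjoint intervals. We call the $B_a$ its \emph{links}.

\begin{lemma}\label{lem:chain}
Let $T$ be a chain with $m=6$, where $S_1,\dots,S_6$ have $\ell$th coordinates $-4,-2,0,2,4,6$ respectively. Suppose that each $|B_a|$ has row and column averages at most $\Gamma\ge1$, and put $b_a=\|B_a\|$. Then
\[\|T\|_\wk\le\Gamma^{O(1)}\,b_3\,(b_2b_4)^{3/4}(b_1b_5)^{9/16}.\]
\end{lemma}

\begin{proof}
Applying \eqref{eq:CS} at a link produces two symmetric chains, each at most twice as wide. We nest at most five such steps. Since $11\cdot2^5<n$, each reflection cuts its chain only at the chosen link.

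Cutting a chain with links $B_1,B_1^*$ at its first link gives one chain with no links and one of the same kind as before. Doing this twice and then using $\|\cdot\|_1$ shows that its weak norm is at most $\Gamma^{O(1)}b_1^{3/2}$. Cutting a chain with links $B_1,B_2,B_2^*,B_1^*$ at its second link gives one chain with links $B_1,B_1^*$ and one of the same kind as before. Doing this twice gives the bound $\Gamma^{O(1)}(b_2b_1^{3/4})^{3/2}$. Finally, cut $T$ at $B_3$ and use this bound for both folds.
\end{proof}

\subsection{Exponential sums}
Let $\KK$ be the fraction field of $\OO$, and let $\KK_\infty$ be $\R$ or $\F_q((1/t))$. Write $e(\cdot)$ for the standard character of $\T=\KK_\infty/\OO$, and $\|\alpha\|_\T$ for the distance from $\alpha$ to $\OO$.

Let $J$ be the set of multi-indices $j\in\Z_{\ge0}^r$ with $1\le|j|\le k$. When $\OO=\F_q[t]$, we omit those divisible by $p$. Put $Y(y)=(y^j)_{j\in J}$. Every monomial of degree between $1$ and $k$ is uniquely of the form $(y^j)^{p^v}$ with $j\in J$, where $p^v=1$ over $\Z$. Hence
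\begin{equation}\label{eq:L}
F(y)=F(0)+L(Y(y)),\qquad Y(y+b)-Y(b)=\Psi_b(Y(y))
\end{equation}
for additive polynomial maps $L$ and $\Psi_b$. The map $\Psi_b$ is unitriangular, so it is an automorphism over any $\OO$-algebra containing the coordinates of $b$.

A \emph{place} $\fp$ is a prime $P$ of $\OO$ or $\infty$. For a prime, let $\OO_P$ be the completion and put $\varpi_P=P$. For $\F_q[t]$, put $\OO_\infty=\F_q[[1/t]]$, $\varpi_\infty=1/t$ and $|\infty|=q$. For $\Z$, put $\OO_\infty=[0,1)$, $\varpi_\infty=1/2$ and $|\infty|=2$.

The probability space $X_\fp=\OO_\fp^J$ is tiled by translates of $\prod_j\varpi_\fp^{e|j|}\OO_\fp$. These are the \emph{cells of depth $e$}, and $E_e$ denotes averaging over them. Put
\[K_\fp f(x)=\E_{y\in\OO_\fp^r}f(x+Y(y)),\]
where $f$ is taken to be zero outside $X_\fp$. If we restrict $K_\fp$ to a cell and rescale, we recover a multiple of $K_\fp$.

Let $\widehat\OO=\prod_P\OO_P$. The characters of $\widehat\OO^J$ are $e(\beta\cdot x)$ with $\beta\in(\KK/\OO)^J$, and $\den\beta$ denotes the least common denominator. Put $S(\beta)=\E_{y\in\widehat\OO^r}e(\beta\cdot Y(y))$ and $S_\infty(\theta)=\E_{y\in\OO_\infty^r}e(\theta\cdot Y(y))$.

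\begin{lemma}\label{lem:local}
We have $\|K_P-E_0\|\ll|P|^{-1/2}$. Moreover, for some $c_1>0$,
\[\|K_\fp(1-E_e)\|,\ \|(1-E_e)K_\fp\|\ll|\fp|^{-c_1e},\qquad S(\beta)\ll|\den\beta|^{-c_1},\qquad S_\infty(\theta)\ll(1+|\theta|)^{-c_1}.\]
\end{lemma}

\begin{proof}
The nontrivial eigenvalues of $K_P$ are $\E_ye(g(y)/P^m)$, where $m\ge1$ and $g=\sum_{j\in J}a_jy^j$ is nonzero modulo $P$.

Suppose that $m\ge2$. By Taylor expansion, the average is at most the measure of the set where $\nabla g\equiv0\pmod{P^{\lfloor m/2\rfloor}}$. Some coefficient of $\nabla g$ is a unit, or has bounded valuation if $\OO=\Z$ and $P\le k$. So this measure is $O(1/|P|)$. It is also $O(|P|^{-cm})$, by Lagrange interpolation and induction on $r$.

Suppose that $m=1$. Write $g=\sum_ig_i(y')y_1^i$ modulo $P$, where $y_1$ is a variable that occurs. Over $\Z$, Weil's bound in $y_1$ applies for all but a proportion $O(1/|P|)$ of $y'$. In characteristic $p$, we first use the invariance of the trace under Frobenius to replace $g$ by a polynomial in $y_1$ with exponents $i$ prime to $p$. Its coefficients are $\sum_vg_{ip^v}(y')^{p^{-v}}$. Fix $i$ for which some $g_{ip^v}$ is nonzero, and take $v$ largest. The $p^v$th power of this coefficient is a polynomial in $y'$ of bounded degree. It is nonzero, because for $v>0$ no monomial of $g_{ip^v}$ is a $p$th power. So Weil's bound applies as before.

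This proves the claims at the primes, and the bound on $S(\beta)$ follows by multiplicativity. The place $\infty$ of $\F_q[t]$ is treated in the same way. Over $\R$, the bound on $S_\infty$ is van der Corput's estimate. It implies that translation by $z$ changes $K_\infty f$, viewed on $\R^J$, by $O(|z|^c\|f\|_2)$ in $L^2$. The same holds for the adjoint, and the operator bounds follow.
\end{proof}

Let $M=2^m$ or $M=t^m$. Write $S_M(\alpha)$ for the average of $e(\alpha\cdot Y(y))$ over $y\in\OO^r\cap M\OO_\infty^r$.

\begin{lemma}\label{lem:weyl}
If $|S_M(\alpha)|\ge\zeta$ with $0<\zeta\le1/2$, then some nonzero $\fq\in\OO$ satisfies $|\fq|\le\zeta^{-O(1)}$ and $\|\fq\alpha_j\|_\T\le\zeta^{-O(1)}|M|^{-|j|}$ for all $j\in J$.
\end{lemma}

Over $\Z$ this is the standard multidimensional Weyl inequality (see \cite[Section 8]{GT}). For related estimates over $\F_q[t]$, see \cite{LLW}. We give a proof in that case.

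\begin{proof}
Put $\eta=1+\log_q(1/\zeta)$. We may assume that $m/\eta$ is large. Let $H_m(\fq,l)$ be the group of $x\in\fq\OO^J$ with $\deg x_j\le|j|m-l$ for all $j$. We must show that $e(\alpha\cdot x)$ is trivial on some $H_m(\fq,l)$ with $\deg\fq,l\ll\eta$. Call $j$ \emph{live} if $e(\alpha_jx_j)$ is nontrivial on $\deg x_j\le|j|m$. If no index is live, we are done. Otherwise choose a live $j$ whose total base $p$ digit sum $D$ is largest.

\emph{Step 1: the conclusion holds for $\alpha_j$.} The \emph{bias} of an $\F_p$-multilinear form is the average of its character. It does not decrease when a variable is restricted to a subspace. Also $\operatorname{bias}(T-T')\ge\operatorname{bias}(T)\operatorname{bias}(T')$, by a theorem of Lovett \cite{Lo}.

Write $y^j=\prod_{a=1}^Dy_{i_a}^{p^{v_a}}$ according to the digits of $j$, with $v_1=0$. Apply Weyl differencing $D$ times, and restrict the $a$th difference to the $i_a$th axis. This gives a form $\sum_{v'}\gamma_{v'}\prod_ah_a^{p^{v'_a}}$ of bias $q^{-O(\eta)}$. Every tuple $v'$ that occurs has minimum $0$, and $\gamma_v\in\F_p^\times\alpha_j$.

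The substitution $h_a\mapsto t^{n_a}h_a$ multiplies the $v'$ term by $t^{\sum_a n_ap^{v'_a}}$. For $v'\ne v$ the vectors $(p^{v_a})$ and $(p^{v'_a})$ are not proportional. So the difference of two suitable substitutions removes the $v'$ term and keeps the $v$ term. After $O(1)$ such steps only $\gamma\prod_ah_a^{p^{v_a}}$ remains, where $\gamma$ is $\alpha_j$ times a nonzero polynomial of bounded degree. Averaging over $h_1$, we find that $\|\gamma\prod_{a\ge2}h_a^{p^{v_a}}\|_\T<q^{-m+O(1)}$ with probability $q^{-O(\eta)}$.

Now suppose that $\|\gamma'h^{p^v}\|_\T<q^{-l}$ for a proportion $q^{-O(\eta)}$ of the $h$ of degree at most $m-O(1)$, where $l\ge m/2$. These $h$ form a subspace, which contains some $h_0\ne0$ of degree $O(\eta)$. Let $\theta$ be the fractional part of $\gamma'h_0^{p^v}$. The degrees of those $h$ for which $h_0h$ lies in the subspace run from $0$ to $m-O(\eta)$, with gaps $O(\eta)$. For such $h$, the number $|\theta h^{p^v}|$ never lies in $[q^{-l},1)$. Hence $|\theta|\le q^{-l-p^vm+O(\eta)}$. Apply this to $h_2,\dots,h_D$ in turn, fixing $h_0$ each time by the pigeonhole principle. We obtain $g\ne0$ with $\deg g\ll\eta$ and $\|g\alpha_j\|_\T\le q^{-|j|m+O(\eta)}$.

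\emph{Step 2: induction.} Put $m'=m-\lceil C\eta\rceil$ with $C$ large. On some progression $y=b+gz$ with $\deg z\le m'$, the average still has absolute value at least $\zeta$. As a function of $z$, its phase is a constant plus $\alpha'\cdot Y(z)$, where $e(\alpha'\cdot x)=e(\alpha\cdot\Psi_b((g^{|i|}x_i)_i))$.

By Lucas's theorem, $x_i$ enters a coordinate $j'\ne i$ of $\Psi_b$ only if $j'$ has larger digit sum than $i$. So no new index of digit sum at least $D$ is live for $(\alpha',m')$, and $j$ is no longer live. The numbers of live indices of each digit sum therefore decrease lexicographically. By induction, $\alpha'$ is trivial on some $H_{m'}(\fq,l)$ with $\deg\fq,l\ll\eta$. Since $\Psi_b$ permutes $H_m(\fq g^k,l+k(m-m'))$, the character $\alpha$ is trivial on this group.
\end{proof}

The last lemma of this section uses Tits's elimination for additive polynomials (see \cite[Appendix B]{CGP}).

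\begin{lemma}\label{lem:kernel}
If $e(\beta\cdot x)$ is nontrivial on $\ker L\subset\OO^J$, then it is nontrivial on an element of $\ker L$ whose coordinates have size $O_F(|\den\beta|^{O(1)})$.
\end{lemma}

\begin{proof}
Over $\Z$ the kernel is finitely generated, so let $\OO=\F_q[t]$. For each variable $x_j$ that occurs in $L$, let $c_jx_j^{p^{e_j}}$ be its leading term. Suppose that $\sum_jc_ja_j^{p^{e_j}}=0$, with $a_j\in\KK$ not all zero. Choose $i$ with $a_i\ne0$ and $e_i$ largest. Substitute $x_i\mapsto a_ix_i$, and $x_j\mapsto x_j+a_jx_i^{p^{e_i-e_j}}$ for the other $j$ with $a_j\ne0$. This lowers the degree in $x_i$ and preserves the other degrees. After $O(1)$ steps we have an additive automorphism $\psi$ over $\KK$, of degree $O(1)$, such that the leading terms of $L\circ\psi$ satisfy no such relation.

We now use $c_j,e_j$ for $L\circ\psi$ and put $e=\max e_j$. The vectors $t^{lp^{e_j}}c_j$ with $0\le l<p^{e-e_j}$ are then independent over $\KK^{p^e}$. They remain independent over $\KK_\infty^{p^e}$, because $1,t,\dots,t^{p^e-1}$ is a basis of both $\KK/\KK^{p^e}$ and $\KK_\infty/\KK_\infty^{p^e}$. Hence $|\sum_jc_jx_j^{p^{e_j}}|\gg_F\max_j|x_j|^{p^{e_j}}$.

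It follows that the variables occurring in $L\circ\psi$ are bounded on $\psi^{-1}(\ker L)$. Their denominators are also bounded, so they take finitely many values. Set these variables to zero, and let the others range over the multiples of a suitable fixed polynomial. This gives a subgroup $\phi(\OO^{J'})$ of finite index in $\ker L$, where $\phi$ has coefficients in $\OO$ and degree $O(1)$. Finally, $e(\beta\cdot\phi(z))$ depends only on $z$ modulo $\den\beta$.
\end{proof}

\section{The construction at a single prime}\label{sec:prime}

Let $V$ be a finite set and let $K(x,y)\ge0$ have all row and column averages equal to $1$. Put $K'(x,y)=K(x,y)-1$, and suppose that $\|K'\|\le\rho$, where $\rho$ is sufficiently small. We write $\varrho=\rho^{1/20}$. All constants in this section are absolute.

For a slot $a$, define $a^\pm$ by $a^\pm_\ell=a_\ell\pm2(-1)^{a_\ell}$ for all $\ell$. These two maps are inverse to each other and commute with every reflection. Fix
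\[u=(0,\dots,0),\qquad v=u^+=(2,\dots,2).\]
We want a reflection positive form that is within about $\varrho^{41}$ of a form divisible by $K(x_u,x_v)$.

The shape of the construction is dictated as follows. By symmetry we need a term $K'(x_a,x_{a^+})$ for every $a$. By \eqref{eq:dom}, positivity then requires terms that glue slots to their mirror images. Divisibility requires certain products of these two kinds of terms. Positivity for those products requires still more terms, and the point is that these last terms are either small in the weak norm or easy to make divisible.

\subsection{Stars}
A \emph{star} is a labelling $\varphi$ in which each slot is unused, a \emph{centre}, an \emph{out-leg} or an \emph{in-leg}. It defines the cluster
\[[\varphi]=\E_{x\in V}\prod_{\text{centres}}f_i(x)\prod_{\text{out-legs}}(K'f_i)(x)\prod_{\text{in-legs}}(K'^*f_i)(x),\]
and $\|[\varphi]\|_1\le2^d$. If $\sigma$ cuts its support, then \eqref{eq:CS} and \eqref{eq:dom} apply with $B$ the identity, and the folds are $[\varphi^\pm]$.

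\begin{lemma}\label{lem:pure}
If a star has a leg and no centre, then $\|[\varphi]\|_\wk\ll\rho^2$.
\end{lemma}

\begin{proof}
Fix $\Lambda$ and the $F_i$ in the definition of the weak norm. Consider labellings $\psi$ of the following kind. On a nonempty set $S$ of slots, each label is one of the functions $K'F_i$ or $K'^*F_i$. Every other label is one of the given constant vectors or one of the vectors $\frac12(F_i(y)-\E F_i)$. The \emph{value} of $\psi$ is the absolute value of the average over $x$ of $\Lambda$ at these labels, with all the functions evaluated at $x$.

Choose $\psi$ to maximize $4^{-|S|}$ times its value and, subject to this, to maximize $\pi(\psi)$. Let $\tau$ be its value. It suffices to prove that $\tau\ll\rho^2$, and we may assume that $\tau>0$. Then $|S|\ge2$, since the functions have average zero.

As in Lemma~\ref{lem:holder}, $\psi$ is invariant under every reflection that cuts $S$. If a projection $S_\ell$ of $S$ has at least two points, then a reflection next to one of them cuts $S$, so $S_\ell$ contains two consecutive points. If it has a third point, then a neighbouring reflection also cuts $S$, and so $S_\ell=\Z/2n\Z$. Therefore $S=\prod_\ell S_\ell$, where each factor is a point, two consecutive points, or $\Z/2n\Z$. Moreover all slots of $S$ have the same label, say $A=K'F$. The case of $K'^*$ is symmetric.

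Let $(x,y)$ have density $K$ and put $A'=F-\E F$, so that $A(x)=\E[A'(y)\mid x]$. For $D\subset S$, place $A'(y)$ on $D$ and $A(x)$ on $S\setminus D$, and average $\Lambda$ over $(x,y)$. Let $\tau(D)$ be the largest absolute value obtained in this way, over all choices of the constant labels. Then $\tau(\emptyset)=\tau(\{i\})=\tau$ for $i\in S$.

If $\sigma$ cuts $S$ and $D$ lies on one side, then Cauchy--Schwarz gives $\tau(D)^2\le\tau(D\cup\sigma D)\,\tau$. Since $n$ is a power of $2$, repeated doubling takes a single slot to a set $D=S\cap I_+$, for a reflection that cuts $S$. Hence $\tau(D)\ge\tau$.

Now split $K=1+K'$. For fixed $y$, the first part is $2^{|D|}$ times the average for a labelling whose functions lie on $S\setminus D$. We bound the second part by Cauchy--Schwarz, as in \eqref{eq:CS}. This gives
\[\tau\le\tau(D)\le2^{|D|}4^{-|D|}\tau+\rho\,(2^{d}\tau)^{1/2},\]
and so $\tau\ll\rho^2$.
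\end{proof}

Call two slots \emph{adjacent} if they differ by $1$ in one direction and agree in the others. They then have the form $a,\sigma a$, and no other reflection separates them. Call a star \emph{clear} if in some direction all its centres have the same coordinate and no leg has that coordinate. We assign to a star $\varphi$ with at least two slots the \emph{exponent} $m(\varphi)$ in the first row of the following table that applies.

\begin{center}
\begin{tabular}{r|l}
$m(\varphi)$ & star\\ \hline
$1$ & no centre\\
$18$ & two adjacent centres $a,\sigma a$, and exactly two legs $b,\sigma b$, where $b\in\{a^+,a^-\}$\\
$19$ & two adjacent centres and no leg\\
$21$ & clear, with two centres that agree outside one direction\\
$35$ & clear, with four centres that agree outside two directions\\
$41$ & any other star
\end{tabular}
\end{center}

\begin{lemma}\label{lem:weights}
If $\sigma$ cuts the support of $\varphi$, then $m(\varphi^+)+m(\varphi^-)\le2m(\varphi)$. If $\varphi$ has a leg, then $\varrho^{m(\varphi)}\|[\varphi]\|_\wk\ll\varrho^{41}$.
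\end{lemma}

\begin{proof}
The first claim is immediate for the exponents $1$, $19$ and $41$.

Let $m(\varphi)=18$. If the centres are separated, both folds have exponent $18$. Otherwise one fold has no centre. The other has four centres that agree outside two directions, and any third direction shows that it is clear. This suffices, as $1+35=2\cdot18$.

Let $m(\varphi)\in\{21,35\}$. If all centres lie on one side, the sum is at most $1+41\le2m(\varphi)$. Otherwise the centres are not constant in the direction of $\sigma$, so both folds are clear. If the centres split evenly, both folds have exponent at most $m(\varphi)$. If four centres split as one and three, the sum is at most $21+41\le2\cdot35$.

For the second claim, the exponent $41$ is trivial and the exponent $1$ is Lemma~\ref{lem:pure}. For a clear star with a leg, consider the direction that shows it is clear. One of the two reflections next to the centres separates some leg from all the centres. By \eqref{eq:CS} and Lemma~\ref{lem:pure}, the weak norm is $O(\rho)=O(\varrho^{20})$. This settles the exponents $21$ and $35$.

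For the exponent $18$, suppose that the centres have coordinates $0,1$ in the direction in which they differ. The legs then have coordinates $-1,2$ or $-2,3$. The reflection between $1$ and $2$ produces one fold with no centre and one clear fold with legs. So the weak norm is $O(\rho^{3/2})=O(\varrho^{30})$.
\end{proof}

\subsection{The reflection positive form}
Let $H$ be a large constant. A \emph{weighted star} is a cluster $H^{\pi(\varphi)}\varrho^{m(\varphi)}[\varphi]$, where $\varphi$ has at least two slots. We also use three kinds of \emph{basic clusters}. In each of them, $a^+$ is an out-leg and $a^-$ is an in-leg.
\begin{itemize}
\item An \emph{edge} has centre $a$, leg $a^+$ and coefficient $1$. Its density is $K'(x_a,x_{a^+})$.
\item A \emph{path} has centre $a$, legs $a^-$ and $a^+$, and coefficient $1$.
\item A \emph{flag} has two adjacent centres $a,\sigma a$ and one leg, which is $a^+$ or $a^-$. Its coefficient is that of the weighted star with the same centres and no leg.
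\end{itemize}
Let $C_0$ be the sum of all weighted stars and all basic clusters.

The weighted stars with legs are needed for positivity, but we must later remove them without losing H\"older's inequality. For this we enlarge the space. Let $\Sigma$ be the set of stars with at least two slots and at least one leg, and choose a leg $i_\gamma$ of each $\gamma\in\Sigma$. Let $\widetilde U$ be the space of tuples $(f^0,(f^\gamma)_{\gamma\in\Sigma})$ of functions on $V$. The clusters of $C_0$, and the average at unused slots, are applied to $f^0$.

A \emph{$\gamma$-marked star} is a star in which some legs are marked. These legs are applied to $f^\gamma$ in place of $f^0$. A marked star is \emph{allowed} if it has at least two marks, or if it is the image under $G$ of $\gamma$ with only $i_\gamma$ marked. Let $\widetilde C$ be $C_0$ plus the sum of $H^{\pi(\varphi)}\varrho^{m(\varphi)}[\varphi]$ over all allowed marked stars. Here $\pi$ treats the marks as part of the labelling, and $m$ ignores them.

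\begin{proposition}\label{prop:RP}
If $H$ is large, and $\rho$ is small in terms of $H$, then $\exp(\widetilde C)$ is reflection positive.
\end{proposition}

\begin{proof}
We check the hypothesis of Lemma~\ref{lem:exp} for a reflection $\sigma$. The $\sigma$-invariant stars, marked or not, are $\sigma$-positive. Folds have an even number of marks, so they all occur in $\widetilde C$. The other clusters cut by $\sigma$ come in $O(1)$ pairs $T,T^\sigma$, and their number does not depend on $H$.

By \eqref{eq:dom}, it is enough to show the following for each such $T$: its coefficient times $\|B\|$ is at most $H^{-1/2}$ times the geometric mean of the coefficients of its folds. For weighted and marked stars this follows from Lemmas~\ref{lem:pot} and~\ref{lem:weights}.

An edge or a path is cut at one factor $K'$. We take this factor as $B$, so that $\|B\|\le\varrho^{20}$. One of the two slots that it joins is adjacent to its mirror image, and the other is at distance $3$ from its mirror image. The folds of an edge therefore have exponents $19$ and $21$. Those of a path have exponents $18$ and $21$, or $21$ and $19$. The sum is at most $40$ in each case, and $\pi\ge1$.

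A flag has coefficient $O_H(\varrho^{19})$, and we take $B$ to be the identity. Its folds have exponents $18$ and $19$ if the centres are separated, and $1$ and $35$ otherwise. Both sums are less than $38$.
\end{proof}

We now fix $H$. A \emph{colour} is a vector $c\in\R^\Sigma$, and we evaluate a function $f$ with colour $c$ by setting $f^0=f$ and $f^\gamma=c^\gamma f$. Giving each slot a colour turns $\exp(\widetilde C)$ into a form on $\R^V$. Legs vanish on constant functions, so the mass $Z$ of this form does not depend on the colours, and $1\le Z\ll1$.

Put $\widetilde\Lambda=Z^{-1}\exp(\widetilde C)$. Colouring every slot by zero gives the reflection positive form $\Lambda_0=Z^{-1}\exp(C_0)$. By Lemma~\ref{lem:weights} and conditioning, every form $\Lambda'$ obtained from $\widetilde\Lambda$ with colours of size $O(1)$ satisfies
\begin{equation}\label{eq:colours}
\|\Lambda'-\Lambda_0\|_\wk\ll\varrho^{41}.
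\end{equation}

Suppose that for each $\gamma$ the entry $c^\gamma$ is nonzero only at the slot $i_\gamma$. Since $G$ acts freely, the only $\gamma$-marked star that survives is $\gamma$ itself. So with colours of size $O(1)$ we can change the coefficient of each $[\gamma]$ in $C_0$ by any amount $O(\varrho^{m(\gamma)})$.

Call a flag \emph{parallel} if it has centres $u,\sigma u$ and leg $\sigma v$, or centres $v,\sigma v$ and leg $\sigma u$. Its product with $K'(x_u,x_v)$ is $O(\varrho^{19})$ times a star of exponent $18$. We choose colours $(c_i)_{i\in I}$ that delete all weighted stars with legs, and add these products for all parallel flags. Call the resulting form $\Lambda_1=Z^{-1}\exp(C_1)$.

\subsection{Imposing the edge}
Let $W$ be the sum of those terms of $\exp(C_1)$ in which
\begin{itemize}
\item there is no weighted star of exponent $41$,
\item no cluster contains both $u$ and $v$, and
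\item if one of $u,v$ lies in a parallel flag, then the other is unused.
\end{itemize}
We change the coefficient of the empty product in $W$ by $O(\varrho^{41})$, so that $W$ has mass $Z$. For a term of $W$, write $\gamma$ and $\gamma'$ for the clusters containing $u$ and $v$. Either may be empty.

\begin{lemma}\label{lem:errors}
The difference $Z^{-1}K(x_u,x_v)W-\Lambda_1$ is a sum of $O(1)$ terms $T$ with $\|T\|_1\ll1$. Each of them satisfies one of the following.
\begin{enumerate}
\item[(a)] $\|T\|_1\ll\varrho^{41}$.
\item[(b)] Condition on the clusters that contain neither $u$ nor $v$. Then in all but at most four directions, $T$ is $\lambda$ times a chain as in Lemma~\ref{lem:chain}, with $\Gamma\ll1$ and $|\lambda|\,b_3(b_2b_4)^{3/4}(b_1b_5)^{9/16}\ll\varrho^{41}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Terms containing a weighted star of exponent $41$ satisfy (a), and so does the change to the empty product. We ignore these from now on.

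The remaining clusters of $C_1$ that contain both $u$ and $v$ are the edge $K'(x_u,x_v)$ and its products with one other cluster at $u$ or at $v$. That other cluster is an edge, a weighted star of exponent $19$, or a parallel flag. So the terms of $\exp(C_1)$ containing these clusters cancel against terms of $K'(x_u,x_v)W$.

Two kinds of term are left. The first kind is $K'(x_u,x_v)\gamma\gamma'$, times other clusters, where neither $\gamma$ nor $\gamma'$ is parallel and the pair is not one of those just cancelled. The second kind is $\gamma\gamma'$, times other clusters, where one of the two is a parallel flag and the other is nonempty.

Take a direction in which the centres of $\gamma$ agree with each other, and likewise those of $\gamma'$. This excludes at most four directions. In such a direction a non-parallel $\gamma$ is a chain on the coordinates $-4,-2,0$, a non-parallel $\gamma'$ is a chain on $2,4,6$, and a parallel flag is a chain on $0,2$. Missing links are filled in with the constant kernel $1$, and two disjoint chains are combined by tensoring their links.

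The factor $K'(x_u,x_v)$ contributes $\varrho^{20}$ to the expression in (b), and a parallel flag contributes $O(\varrho^{39})$. A non-parallel cluster contributes $O(\varrho^a)$, where
\[a=\begin{cases}15&\text{for an edge,}\\ 26&\text{for a path,}\\ 34&\text{for a flag,}\\ 19,\ 21\text{ or }35&\text{for a weighted star without legs.}\end{cases}\]
For a term of the first kind, either both clusters are nonempty, and the total exponent is at least $20+15+15$, or the only nonempty one has $a\ge21$. For the second kind, the total is at least $39+15$.
\end{proof}

We need one more property of $W$, which the same description of $\gamma$ and $\gamma'$ gives.
\begin{equation}\label{eq:sep}
\begin{gathered}
\text{For each term of $W$, one of the $2w$ reflections that separate $u$ from $v$}\\
\text{has $\gamma$ on the side of $u$ and $\gamma'$ on the side of $v$.}
\end{gathered}
\end{equation}
If neither cluster is parallel, use a direction as in the last proof. If $\gamma$ is parallel, then $\gamma'$ is empty. In the direction in which the centres of $\gamma$ differ, its slots have coordinates $0,1,-1$ or $0,-1,-3$, so the reflection between $1$ and $2$ works. The case of $\gamma'$ is symmetric.

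\section{S\'ark\"ozy's theorem in the product over all places}

Let $X=\prod_\fp X_\fp=X_\infty\times\widehat\OO^J$, with points $x=(x_\infty,x_\fin)$, and let $K=\bigotimes_\fp K_\fp$. A \emph{cell} $\fc$ of $X$ is a product of cells of depths $e_\fp$, almost all zero. Its \emph{size} is $|\fc|=\prod_\fp|\fp|^{e_\fp}$. For a function $h$ on $X$, let $h_\fc$ be its restriction to $\fc$, rescaled to be a function on $X$. This is well defined up to a translation. All functions in this section are bounded, and depend on $x_\fin$ only through a finite quotient.

\begin{proposition}\label{prop:adelic}
There are constants $\kappa,C>0$ with the following property. Let $g(x)=\sum_\beta a_\beta(x_\infty)e(\beta\cdot x_\fin)$ be a real-valued finite sum with $|a_\beta|\le1$, and let $g^R$ be the part with $|\den\beta|\le R$. Let $0<\delta\le1/2$ and $\Theta\ge1$. Suppose that $\E g\ge\delta$ and that
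\begin{equation}\label{eq:L2}
\|(g^R)_\fc\|_2\le\Theta|\fc|^\kappa\quad\text{for all $R$ and all cells $\fc$.}
\end{equation}
Then there are cells $\fc,\fc'$ of size at most $(\Theta/\delta)^C$ such that $|\langle g1_\fc,K(g1_{\fc'})\rangle|\ge(\delta/\Theta)^C$.
\end{proposition}

Put $e_0=\lceil4w^2/c_1\rceil$. We will choose a large constant $Q_0$, then a large integer $m_0$, and then a small $\kappa$. Call a prime \emph{large} if $|P|>Q_0$. We group all other places, including $\infty$, into one factor $X_0$ with operator $K_0$. Its cells of depth $e$ are the products of cells of depth $e$. Put $\mu=\langle1,K_01\rangle$. This is positive and does not depend on $Q_0$.

For a large prime $P$, apply Section~\ref{sec:prime} to the set $V_P$ of cells of depth $e_0$ and the kernel $E_{e_0}K_PE_{e_0}$. By Lemma~\ref{lem:local} we may take $\rho_P\asymp|P|^{-1/2}$. We obtain $\widetilde\Lambda_P$, $\Lambda_{0,P}$, $\Lambda_{1,P}$, $W_P$ and $Z_P$.

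From now on, $\Lambda_0$ and $\Lambda_1$ denote the tensor products over all large primes. We apply them to functions on $X$ by first taking the conditional expectation onto $\prod_PV_P$. Let $\|\cdot\|$ be the seminorm of $\Lambda_0$. It is translation invariant, so averaging over a prime does not increase it. In particular $\|h\|\ge|\E h|$.

We first need an upper bound. Write $h_T$ for the Efron--Stein component of $h$ on $\prod_PV_P$ indexed by a finite set $T$ of large primes. Thus $h_T$ depends only on the coordinates in $T$, and has mean zero in each of them. The next proof follows the method of Keevash, Lifshitz, Long and Minzer \cite{KLLM}.

\begin{lemma}\label{lem:hyper}
Put $c_2=1/(2d^3)$, and let $Q_0$ be large and $\kappa\le c_2/e_0$. Suppose that $\|h_\fc\|_2\le|\fc|^\kappa$ for all cells, and that $h_T=0$ whenever $\prod_{P\in T}|P|<R$. Then $\|h\|\le R^{-c_2}$.
\end{lemma}

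\begin{proof}
Fix $P$ and write $Df=f-\E f$. Every nonconstant term of $\Lambda_{0,P}$ is a product of stars that has a leg or has coefficient $O(\varrho_P)$. By interpolation, legs have norm $O(\rho_P^{2/d})$ on $L^2$ and on $L^d$. Substituting $f_i=\E f_i+Df_i$ and distributing the small factor among the slots, we get
\[\Lambda_{0,P}((f_i))=\prod_i\E f_i+\frac1B\sum_{b=1}^B\E\Big[\prod_{i\in S_b}A_{b,i}Df_i\Big]\prod_{i\notin S_b}\E f_i.\]
Here $B\ll1$, and the $A_{b,i}$ are linear maps to functions on a probability space, with norm $O(|P|^{-1/d^2})$ on $L^2$ and on $L^d$. The terms with $|S_b|=1$ vanish, so we may assume that $|S_b|\ge2$.

Choose $b$ uniformly, and then choose signs $(\epsilon_i)_{i\in S_b}$ uniformly subject to having product $1$. Put $\mathcal A_if=\E f+1_{i\in S_b}\epsilon_iA_{b,i}Df$. Then $\Lambda_{0,P}((f_i))=\E\prod_i\mathcal A_if_i$.

Let $s_P=|P|^{-1/(2d^2)}$, and let $\mathcal G$ be a linear isometry from $L^2(V_P)$ into a space of centred Gaussian variables. Since $\mathcal A_if-\E f$ is symmetric, the binomial theorem gives
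\[\|\mathcal A_if\|_d^d\le\|\E f+s_P\,\mathcal GDf\|_d^d+s_P^d\|Df\|_d^d.\]
Apply H\"older's inequality to the tensor product. Then use this inequality at one prime after another, and finally use Gaussian hypercontractivity. Writing $s_S=\prod_{P\in S}s_P$, we obtain
\[\|h\|^d\le\sum_S\E_{x_S}\Phi_S(x_S)^{d/2},\qquad\text{where}\quad \Phi_S(x_S)=s_S^2\sum_{T\cap S=\emptyset}d^{|T|}s_T^2\,\|h_{S\cup T}(x_S,\cdot)\|_2^2.\]
The sum $\sum_Th_{S\cup T}(x_S,\cdot)$ is a signed sum of $2^{|S|}$ averages of restrictions of $h$ to cells of size $\prod_{P\in S}|P|^{e_0}$. So $\Phi_S\le\prod_{P\in S}4s_P^2|P|^{2e_0\kappa}\le1$. Hence
\[\|h\|^d\le\sum_S\E\Phi_S=\sum_T(d+1)^{|T|}s_T^2\|h_T\|_2^2\le R^{-1/(2d^2)}.\qedhere\]
\end{proof}

Next we define the form that is supported on the true differences:
\[\Lambda=K_0(x_u,x_v)\otimes\bigotimes_{P\text{ large}}Z_P^{-1}K_P(x_u,x_v)W_P.\]
This means that $(x_u,x_v)$ is distributed as $(x,x+Y(y))$ at every place. The other slots are averaged over $X_0$, and at $P$ we insert the density $Z_P^{-1}W_P$, which depends only on cells of depth $e_0$.

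\begin{lemma}\label{lem:compare}
For suitable $Q_0$ and $m_0$, and all sufficiently small $\kappa$, the following holds. If $\|(h_i)_\fc\|\le2|\fc|^{2\kappa}$ for all slots $i$ and all cells $\fc$, then
\[\Big|\Lambda((h_i))-\sum_{\fa,\fb}\langle1_\fa,K_01_\fb\rangle\,\Lambda_0\big((h_u)_\fa,(h_v)_\fb,(h_i)_{i\ne u,v}\big)\Big|\le\frac\mu4,\]
where $\fa$ and $\fb$ range over the cells of depth $m_0$ in $X_0$.
\end{lemma}

\begin{proof}
We will take $\kappa$ so small that $2\kappa de_0\le1/200$ and $|\fa|^{2\kappa}\le2$. The constants before the last paragraph of the proof do not depend on $Q_0$, $m_0$ or $\kappa$.

\emph{Step 1: from $\Lambda_0$ to $\Lambda_1$.} At each large prime choose one colour, either zero or one of the $c_i$, and give it to every slot. Each such choice $c$ defines a translation invariant seminorm $\|\cdot\|_c$. Let $\Omega$ be the supremum of $\|(h_i)_\fc\|_c|\fc|^{-2\kappa}$ over all $c$, $i$ and $\fc$. It is finite, since only finitely many primes are involved.

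We change the colours at one prime $P$ at a time, and use \eqref{eq:colours}. The reflection positive form in the definition of the weak norm is $\bigotimes_{P'\ne P}\widetilde\Lambda_{P'}$. The vectors are restrictions to cells of depth $e_0$ at $P$, averaged over $P$, together with their current colours at the other primes. For the functions $(h_i)_\fc$, these vectors have seminorm at most $\Omega(|\fc||P|^{e_0})^{2\kappa}$. Summing over $P$ gives
\[\Omega^d\le2^d+O\Big(\sum_{P\text{ large}}\varrho_P^{41}|P|^{1/200}\Big)\Omega^d.\]
Since $\varrho_P^{41}\asymp|P|^{-41/40}$, the sum tends to zero as $Q_0\to\infty$. So $\Omega\le3$. The same replacement, with the colour $c_i$ at slot $i$, shows that $\Lambda_0$ and $\Lambda_1$ differ by at most $1/10$ on each tuple in the statement.

\emph{Step 2: from $\Lambda_1$ to $\Lambda$.} For $K_0$ and for each $K_P$, consider the operators $B_e=E_{e+1}KE_{e+1}-E_eKE_e$. By Lemma~\ref{lem:errors}, the factor of $\Lambda$ at $P$ is $\Lambda_{1,P}$ plus errors of two sorts. The \emph{shallow} errors are the terms of that lemma. The \emph{deep} errors are $B_e(x_u,x_v)$ times a term of $Z_P^{-1}W_P$, for $e\ge e_0$. The factor at $X_0$ is $E_{m_0}K_0E_{m_0}$ plus the deep errors $B_e$ with $e\ge m_0$. Every error has $\|\cdot\|_1\ll1$.

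Expand the tensor product, and consider a term with errors at a nonempty set $S$ of factors. We bound the weak norm of the product of these errors in two ways.

First fix a direction. Condition on every error except the shallow ones that are chains in this direction. The tensor product of the remaining chains is again a chain, and the norms of the links multiply. So Lemma~\ref{lem:chain} gives a factor $O(\varrho_P^{41})$ for each of them. Errors of type (a) give this factor by conditioning. Taking the geometric mean over the $w$ directions, we get the bound
\[O(1)^{|S|}\prod_{\text{shallow}}\varrho_P^{41(1-4/w)}.\]

Second, fix a reflection that separates $u$ from $v$. Condition on every error except the deep ones for which it works in \eqref{eq:sep}, and condition on all clusters other than $\gamma$ and $\gamma'$. Then apply \eqref{eq:CS} with $B$ the tensor product of the remaining $B_e$. Taking the geometric mean over the $2w$ reflections, we get the bound
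\[O(1)^{|S|}\prod_{\text{deep}}\|B_e\|^{1/(2w)}.\]

We combine the two bounds with weights $1-1/w$ and $1/w$. As $41(1-4/w)(1-1/w)>40.5$, each shallow error contributes $O(|P|^{-81/80})$. By Lemma~\ref{lem:local}, each deep error at $P$ contributes $O(|P|^{-2e/e_0})$.

At the primes outside $S$ we have $\Lambda_{1,P}$, which is $\widetilde\Lambda_P$ with colours. So Step 1 bounds the seminorms of the vectors on which these errors are evaluated. This costs $|P|^{2\kappa de_0}$ for each shallow error, $|P|^{2\kappa d(e+1)}$ for each deep error, and one overall constant. The errors at $P$ therefore contribute $O(|P|^{-1-1/200})$ in total. This is summable, and we now fix $Q_0$ so that the terms with no error at $X_0$ contribute at most $\mu/20$.

At $X_0$ we have $\|B_e\|\ll_{Q_0}2^{-c_1e}$, and cells of depth $e$ have size $O_{Q_0}(1)^e$. If $\kappa$ is small in terms of $Q_0$, the sum over $e\ge m_0$ is the tail of a fixed geometric series. We fix $m_0$ so that these terms contribute at most $\mu/20$. The term with no errors is the sum in the statement with $\Lambda_1$ in place of $\Lambda_0$, so Step 1 completes the proof.
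\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:adelic}]
By Lemma~\ref{lem:hyper} we have $\|g_\fc\|\le\Theta|\fc|^\kappa$, while $\|g\|\ge\delta$. So some cell $\fc_0$ maximizes $\|g_\fc\||\fc|^{-2\kappa}$. It satisfies $|\fc_0|\le(\Theta/\delta)^{1/\kappa}$ and $\nu:=\|g_{\fc_0}\|\ge\delta$. Put $h=g_{\fc_0}/\nu$. Then $\|h\|=1$ and $\|h_\fc\|\le|\fc|^{2\kappa}$ for all $\fc$.

We first show that $\|h_\fa-h\|$ is small for each cell $\fa$ of depth $m_0$ in $X_0$. For $0\le\lambda\le1$, the functions $h+\lambda(h_\fa-h)$ have seminorm at most $|\fa|^{2\kappa}$, and their average over $\fa$ has seminorm $1$. So each of them has seminorm $1+o(1)$ as $\kappa\to0$. The polynomial $\|h+\lambda(h_\fa-h)\|^d$ in $\lambda$ is therefore $1+o(1)$ on $[0,1]$. Its coefficient of $\lambda^d$ is $\|h_\fa-h\|^d$, which must be $o(1)$. We now fix $\kappa$ so that $\|h_\fa-h\|\le1/(10d)$.

Next we truncate. Suppose that a character $\beta$, restricted to a cell $\fc$, has a nonzero component indexed by $T$. Then $|\den\beta|\le(|\fc|\prod_{P\in T}|P|^{e_0})^k$. So Lemma~\ref{lem:hyper} gives
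\[\|(g-g^R)_\fc\|\le2\Theta|\fc|^\kappa\min\big(1,(|\fc|R^{-1/k})^{c_2/e_0}\big)\le2\Theta|\fc|^{2\kappa}R^{-\kappa/k}.\]
Hence there is $R=(\Theta/\delta)^{O(1)}$ such that $h'=(g^R)_{\fc_0}/\nu$ satisfies $\|(h-h')_\fc\|\le|\fc|^{2\kappa}/(10d)$ for all $\fc$.

Place $h$ at the slots $u,v$ and $h'$ at all others. By Lemma~\ref{lem:holder}, each value of $\Lambda_0$ in Lemma~\ref{lem:compare} is at least $2-(1+\frac1{10d})^d\ge1/2$. Therefore
\[\Lambda(h,h,h',\dots,h')\ge\mu/4.\]

Finally, average each copy of $h'$ over $X_0$ and expand it into $R^{O(1)}$ characters, with coefficients at most $1/\delta$. Each choice of characters involves a set $T$ of large primes with $\prod_{P\in T}|P|\le R^d$. Integrate out all slots other than $u$ and $v$. No cluster of $W_P$ contains both $u$ and $v$, and each cluster is translation invariant. So for $P\notin T$ the factor $Z_P^{-1}W_P$ becomes $1$, and for $P\in T$ it becomes a function on $V_P\times V_P$ that is $O(1)$.

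It follows that $\Lambda(h,h,h',\dots,h')$ is a combination of $R^{O(1)}$ quantities $\langle h1_\fc,K(h1_{\fc'})\rangle$. The cells have size $R^{O(1)}$ and the coefficients are $(R/\delta)^{O(1)}$. One of these quantities has absolute value at least $(\delta/R)^{O(1)}$. Undoing the rescaling of $\fc_0$ and the division by $\nu$ proves the proposition.
\end{proof}

\section{S\'ark\"ozy's theorem in $\F_q[t]$ and $\Z$}

We now prove Theorem~\ref{thm:main}. We lift the given set to a function on $X$ and show that it satisfies \eqref{eq:L2}. The circle method then shows that all the correlations in Proposition~\ref{prop:adelic} are small.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We begin with the use of intersectivity. Recall $L$ from \eqref{eq:L}. Every subgroup of $\OO^s$ is an intersection of subgroups of finite index. Applying this to $L(\OO^J)$ shows that $F(0)=-L(x_0)$ for some $x_0\in\OO^J$. Thus $F(y)=L(Y(y)-x_0)$.

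For $\fq\ne0$, the group $L(\fq\OO^J)$ has finite index in $L(\OO^J)$. It is therefore the intersection of $L(\OO^J)$ with a subgroup of finite index in $\OO^s$, and so it contains a value of $F$. This says that $Y(y)-x_0\in\ker L+\fq\OO^J$ for some $y$. By compactness there is $b\in\widehat\OO^r$ such that
\begin{equation}\label{eq:root}
z_0:=Y(b)-x_0\ \text{ lies in the closure of $\ker L$ in $\widehat\OO^J$.}
\end{equation}
We use nothing else about $F$. When $L$ is linear, the same argument needs only the subgroups $\fq\OO^s$. This justifies the description of intersectivity in the introduction.

\emph{The lift.} Let $A$ be a set as in the definition of $\alpha_F(N)$, with $N$ large. Choose $M$, a power of $2$ or of $t$, such that $|M|\asymp_FN^{1/k}$ and $L$ maps the box
\[\mathcal B=\{x\in\OO^J:\iota(x)\in X_\infty\},\qquad\iota(x)=(x_j/M^{|j|})_j,\]
into the cube that contains $A$. By averaging, there is $z\in\OO^s$ such that the function $f(x)=1_{\mathcal B}(x)1_A(z+L(x))$ has mean at least $\delta$ on $\mathcal B$, where $1/2\ge\delta\gg_F|A|/N^s$.

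Let $R_1=|M|^{c_3}$, where $c_3>0$ is small in terms of $\OO,k,r$. For a cell $\fa$ of $X_\infty$ of a fixed size $\asymp R_1$ and for $x_\infty\in\fa$, put
\[a_\beta(x_\infty)=\E_{x\in\iota^{-1}(\fa)}f(x)e(-\beta\cdot x),\qquad g_0(x)=\sum_{|\den\beta|\le R_1}a_\beta(x_\infty)e(\beta\cdot x_\fin).\]

We claim that for every $R$ and every $x_\infty$, the root mean square of $g_0^R$ on a residue class $a+\fq\widehat\OO^J$ is $O(|\fq|^{\kappa/k})$. As $|g_0^R|\le R_1^{O(1)}$, we may assume that $R\le R_1$ and $|\fq|\le R_1^{O(1)}$.

Group the frequencies into cosets of $\fq^{-1}\OO^J$. Different cosets are orthogonal on the residue class. On each coset, $\fn=\den(\fq\beta)$ is constant, and $\den\beta=\fd\fn$ for some $\fd\mid\fq$. Let $\tau$ denote the divisor function. By M\"obius inversion, the condition $|\den\beta|\le R$ is a combination of the conditions $\den\beta\mid\fd\fn$ for $\fd\mid\fq$, with coefficients at most $\tau(\fq)$.

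Each of these conditions selects either nothing or a coset $\beta_1+\fe^{-1}\OO^J$, where $\fe=\gcd(\fq,\fd\fn)$. The sum of $a_\beta e(\beta\cdot a)$ over this coset is, up to a bounded factor, the average of $f(x)e(-\beta_1\cdot x)$ over $x\in\iota^{-1}(\fa)$ with $x\equiv a\pmod\fe$. For fixed $\fd$ and $\fe$, the frequencies $\beta_1$ arising from different cosets are distinct modulo $\fe^{-1}\OO^J$. There are $R_1^{O(1)}$ of them, and their characters have inner products $O(R_1^{O(1)}/|M|)$ on this set. By Bessel's inequality, the squares of the averages sum to $O(1)$. The root mean square is therefore $O(\tau(\fq)^3)$, and the claim follows from the divisor bound.

Let $g_1$ be the average of the translates of $g_0$ by the closure of $\ker L$. This deletes the frequencies that are nontrivial on $\ker L$. Inside $\mathcal B$ the function $f$ is invariant under $\ker L$. So Lemma~\ref{lem:kernel} shows that each deleted $a_\beta$ is $O_F(R_1^{O(1)}/|M|)$. Hence $|g_1-g_0|\ll_F|M|^{-1/2}$.

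Finally put $g(x)=g_1(x_\infty,\Psi_b(x_\fin))$. The automorphism $\Psi_b$ preserves every $\fq\widehat\OO^J$, and so it preserves denominators. The finite part of a cell $\fc$ is a union of residue classes to a modulus $\fq$ with $|\fq|\le|\fc|^k$. So the claim shows that $g$ satisfies \eqref{eq:L2} with $\Theta\ll1$. Also $\E g\ge\delta$.

Proposition~\ref{prop:adelic} now gives cells $\fc,\fc'$ of size $\delta^{-O(1)}$. Put $D=\Psi_b(\fc)$ and $D'=\Psi_b(\fc')+z_0$, where these operations act on $x_\fin$. By \eqref{eq:L}, \eqref{eq:root} and the invariance of $g_1$ under $z_0$, the correlation in the proposition equals
\[\mathcal I=\E_{x,y}\,(g_11_D)(x)\,(g_11_{D'})\big(x_\infty+Y(y_\infty),\,x_\fin+Y(y_\fin)-x_0\big).\]
Thus $|\mathcal I|\ge\delta^{O(1)}$. We may assume that $|\fc|^k,|\fc'|^k\le R_1^{1/2}$, since otherwise $\delta\le R_1^{-c}$ and we are done.

\emph{The circle method.} Put $\phi(x)=f(x)1_D(\iota(x),x)$, and define $\phi'$ in the same way from $D'$. If $\phi(x)\phi'(x+Y(y)-x_0)\ne0$, then $F(y)\in A-A$, and so $F(y)=0$. This holds for a proportion $O(1/|M|)$ of $y\in\OO^r\cap M\OO_\infty^r$. Writing $\widehat\phi(\alpha)=|\mathcal B|^{-1}\sum_x\phi(x)e(-\alpha\cdot x)$, we get
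\begin{equation}\label{eq:count}
|\mathcal B|\int_{\T^J}\overline{\widehat\phi(\alpha)}\,\widehat{\phi'}(\alpha)\,S_M(\alpha)\,e(-\alpha\cdot x_0)\,d\alpha\ll|M|^{-1}.
\end{equation}
On the other hand, Plancherel's theorem on $\KK_\infty^J\times\widehat\OO^J$ gives
\begin{equation}\label{eq:model}
\mathcal I=\sum_\beta\int_{\KK_\infty^J}\overline{\widehat{g_11_D}(\theta,\beta)}\;\widehat{g_11_{D'}}(\theta,\beta)\,S_\infty(\theta)S(\beta)\,e(-\beta\cdot x_0)\,d\theta.
\end{equation}

Let $R_2$ be a sufficiently small fixed power of $R_1$. The major arcs consist of the points $\alpha=\beta+(\theta_j/M^{|j|})_j$ with $|\den\beta|\le R_2$ and $|\theta|\le R_2$. They are disjoint, and $|\mathcal B|\,d\alpha=d\theta$ on them. By Lemma~\ref{lem:weyl} and Parseval's identity, the rest of $\T^J$ contributes $O(R_2^{-c})$ to \eqref{eq:count}. By Lemma~\ref{lem:local} and the bound $\|g_1\|_2\ll1$, the other pairs $(\theta,\beta)$ contribute $O(R_2^{-c})$ to \eqref{eq:model}.

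On the major arcs, splitting $y$ into residue classes gives
\[S_M(\alpha)e(-\alpha\cdot x_0)=S_\infty(\theta)S(\beta)e(-\beta\cdot x_0)+O_F(R_2^{O(1)}/|M|).\]
The set $D$ is periodic in $x_\fin$ to a modulus of size at most $R_1^{1/2}$. So $1_D(x)e(-\beta\cdot x_\fin)$ involves only frequencies that were kept in $g_0$. Also, $e(\theta\cdot x_\infty)$ varies by $O(R_2/R_1)$ on each $\fa$. Hence
\[\widehat{g_11_D}(\theta,\beta)=\widehat\phi(\alpha)+O_F(R_2/R_1),\]
and the same holds for $D'$ and $\phi'$. So the major arc parts of \eqref{eq:count} and \eqref{eq:model} differ by $O_F(R_2^{O(1)}/R_1)$.

We conclude that $\delta^{O(1)}\le|\mathcal I|\ll_FR_2^{-c}$. All exponents depend only on $\OO$, $k$ and $r$. Therefore $|A|\ll_FN^{s-c}$ for some $c=c(\OO,k,r)>0$.
\end{proof}

\end{document}
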